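\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,enumerate}

\newcommand{\gauss}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\Ext}{{\textstyle\bigwedge}}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{conjecture}[equation]{Conjecture}
\numberwithin{equation}{section}

\begin{document}

\title[Large Linear Sections]{Large Linear Sections of Grassmann Graphs and Dual Polar Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{51E20; 05D05; 14M15; 94B27}

\begin{abstract}
We study the vertex sets that a subspace cuts out of a Grassmann graph in its Pl\"ucker embedding, or out of the dual polar graph of a quadric in its spin embedding. Maximal Erd\H{o}s-Ko-Rado sets have this form. We show that, over every finite field and for subspaces of every dimension, the maximum size is attained by a union of Schubert cells. For Grassmannians this proves the conjecture of Hansen, Johnsen, and Ranestad on the higher weights of Grassmann codes. The proof supplies a shifting technique for subspaces, with the following consequences.
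\begin{enumerate}[(a)]
\item For all $r\ge3$ and all values of the other parameters, we classify the largest $r$-wise $t$-intersecting sets of $k$-subspaces of $\bbF_q^n$.
\item The Erd\H{o}s matching conjecture for vector spaces is true.
\item The problem of the largest $\{0,1,\ldots,t\}$-cliques in the dual polar graph of a quadric reduces to a weighted problem on shifted families of sets.
\end{enumerate}

\smallskip
\noindent\textbf{Erd\H{o}s-Ko-Rado Theorem; Shifting; Polar Space; Grassmann Code}
\end{abstract}

\maketitle

\section{Introduction}

A set of $k$-subspaces of $\bbF_q^n$ is \emph{$t$-intersecting} if any two members meet in dimension at least $t$, that is, span at most $m=2k-t$ dimensions. Such sets are the $\{0,1,\ldots,k-t\}$-cliques of the Grassmann graph. They are also called \emph{EKR sets}, after the theorem of Erd\H{o}s, Ko, and Rado on finite sets \cite{EKR}. Their maximum size was found by Hsieh \cite{Hsieh} and by Frankl and Wilson \cite{FW}, and Tanaka \cite{Tanaka} completed the classification of the largest examples.

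\begin{theorem}[Hsieh, Frankl and Wilson]\label{thm:FW}
Let $k\le m<\min\{n,2k\}$. If any two members of a set $Y$ of $k$-subspaces of $\bbF_q^n$ span at most $m$ dimensions, then
\[
|Y|\le\max\left\{\gauss{m}{k},\gauss{n-2k+m}{m-k}\right\}.
\]
\end{theorem}

In a polar space of rank $d$, a \emph{$(d,t)$-EKR set} is a set of generators that pairwise meet in codimension at most $t$. The cases $t=2$ and $t=d-1$ were studied by Brouwer and Hemmeter \cite{BH} and by Pepe, Storme, and Vanhove \cite{PSV}. Ihringer and Metsch \cite{IM} classified the largest examples for $t$ up to a constant multiple of $\sqrt d$. They observed that eigenvalue bounds are far from the truth for most $t$, and they asked for an algebraic approach.

For finite sets, the usual tool beyond the reach of eigenvalues is \emph{shifting} \cite{Frankl}. It does not carry over to subspaces in an obvious way; see Czabarka \cite{Cz} for one approach. In this paper we shift the linear span of a family rather than its members.

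Embed the $k$-subspaces by Pl\"ucker coordinates and the generators of a quadric by spinors. A \emph{linear section} is the set of all vertices that lie in a given subspace of the ambient space. Balls are linear sections. A maximal EKR set is an intersection of balls, so it is a linear section too. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $q$ be a prime power. Let $X$ be the set of $k$-subspaces of $\bbF_q^n$ in the Pl\"ucker embedding, or the set of generators of a non-singular quadric over $\bbF_q$ in the spin embedding. Among the subspaces of the ambient space of any given dimension, the largest number of elements of $X$ is attained by the span of a union of Schubert varieties belonging to one flag.
\end{theorem}

An explicit form is given in Theorem \ref{thm:explicit}. For Grassmannians, the maxima in question determine the higher weights of the Grassmann codes. These were studied by Nogin \cite{Nogin} and by Ghorpade and Lachaud \cite{GL}, and Theorem \ref{thm:main} was conjectured by Hansen, Johnsen, and Ranestad \cite{HJR1,HJR2}. Ghorpade, Johnsen, Patil, and Pillai \cite{GJPP} treated $k=2$. To our knowledge the general case was open.

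The proof preserves intersection conditions. This allows us to extend Theorem \ref{thm:FW} from two members to any number of members. Here and below, the $r$ members need not be distinct.

\begin{theorem}\label{thm:rwise}
Let $r\ge3$ and $k\le m<\min\{n,rk\}$. Write $m-k=(r-1)u+\rho$ with $0\le\rho\le r-2$. Let $Y$ be a set of $k$-subspaces of $\bbF_q^n$, of maximum size subject to the condition that any $r$ members span at most $m$ dimensions. Then one of the following holds.
\begin{enumerate}[(a)]
\item $Y$ consists of all $k$-subspaces of a fixed $m$-space.
\item $Y$ consists of all $k$-subspaces that meet a fixed $(k-u+\rho)$-space in dimension at least $k-u$.
\end{enumerate}
The two examples coincide if $u=0$. If $u\ge1$, then the first is larger for $n<rk+\rho$ and the second is larger for $n>rk+\rho$.
\end{theorem}

By duality, this classifies the largest $r$-wise $(n-m)$-intersecting sets of $(n-k)$-subspaces. The bound was known for $m=n-1$ \cite{CP} and in certain ranges of large dimension \cite{CLLW}. For the set version of the problem see \cite{FK}.

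The case $m=rk-1$ is the vector space version of the matching conjecture of Erd\H{o}s \cite{Erdos}. It was formulated by Feng, Shangguan, Yang, and Zhang \cite{FSYZ}, who proved special cases.

\begin{cor}\label{cor:matching}
Let $n\ge(s+1)k$. If a set $Y$ of $k$-subspaces of $\bbF_q^n$ has no $s+1$ members whose sum is direct, then
\[
|Y|\le\max\left\{\gauss{(s+1)k-1}{k},\ \gauss nk-q^{ks}\gauss{n-s}{k}\right\}.
\]
\end{cor}

Degenerating a subspace of an exterior algebra to the span of a shifted family is not new, nor is the fact that wedge identities survive this process. These ideas underlie Kalai's algebraic shifting \cite{Kalai} and the work of Scott and Wilmer \cite{SW} and of Woodroofe \cite{Woodroofe}. Knutson \cite{Knutson} also interprets combinatorial shifts as degenerations. Those arguments control dimensions. The additional ingredient here is Lemma \ref{lem:compress}, which shows that suitable degenerations never decrease the number of rational points.

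Section \ref{sec:setup} fixes the notation. Section \ref{sec:property} contains the compression lemma, and Section \ref{sec:main} deduces Theorem \ref{thm:main}. Section \ref{sec:gens} applies the method to $(d,t)$-EKR sets. After some estimates in Section \ref{sec:ineq}, we solve a weighted problem on sets in Section \ref{sec:weighted}. Theorem \ref{thm:rwise} is proved in Section \ref{sec:proof}.

\section{Combinatorial Properties of Subspaces and Generators}\label{sec:setup}

All dimensions are vector space dimensions, and $\gauss nk$ denotes the Gaussian coefficient. We write $[a,b]$ for the set of integers from $a$ to $b$, and $[n]=[1,n]$.

We treat two geometries in parallel. In each there is a set $X$, a vector space $\Sigma$ over $\bbF_q$, and a subspace $\Sigma_L\le\Sigma$ for every $L\in X$. All $\Sigma_L$ have the same dimension. Certain elements $L_A\in X$ are indexed by sets $A$, and $\Sigma$ is the direct sum of the spaces $\Sigma_A:=\Sigma_{L_A}$. For a subspace $S\le\Sigma$ and a family $\cF$ of index sets, put
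\[
Y(S)=\{L\in X:\Sigma_L\subseteq S\},\qquad S_\cF=\bigoplus_{A\in\cF}\Sigma_A .
\]
We also specify weights $w(A)$ and a list of \emph{moves} on index sets. Each move comes with linear maps $\nu$ of $\Sigma$.

\subsection*{Subspaces}
Let $X$ be the set of $k$-subspaces of a space $V$ with basis $v_1,\ldots,v_n$. Put $\Sigma=\Ext^kV$ and $\Sigma_L=\Ext^kL$. The index sets are the $k$-subsets $A=\{a_1<\dots<a_k\}$ of $[n]$, and
\[
L_A=\langle v_i:i\in A\rangle,\qquad w(A)=q^{\sum_j(a_j-j)} .
\]
For $i<j$ there is a move \emph{replace $j$ by $i$}, which applies if $j\in A$ and $i\notin A$. Its maps $\nu$, one for each scalar $\lambda\ne0$, replace the factor $v_j$ of a monomial by $\lambda v_i$ and kill the monomials without $v_j$.

\subsection*{Generators}
Let $X$ be the set of generators of a non-singular quadratic space $(V,Q)$ of Witt index $d$. Write
\[
V=\langle x_1,y_1\rangle\perp\dots\perp\langle x_d,y_d\rangle\perp V_0,
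\]
where $Q(\lambda x_i+\mu y_i)=\lambda\mu$ and $V_0$ is anisotropic of dimension $e$. The values $e=0,1,2$ give $Q^+(2d-1,q)$, $Q(2d,q)$, and $Q^-(2d+1,q)$. If $e\ge1$, we scale $Q$ so that $V_0$ represents $1$.

Let $C$ be the Clifford algebra, in which $v^2=Q(v)$, and let $\Sigma$ be a non-zero finite left $C$-module. For $L\in X$, let $\hat L\in C$ be the product of a basis of $L$, and put $\Sigma_L=\hat L\Sigma$. If $\Sigma$ is irreducible, then $L\mapsto\Sigma_L$ is the spin embedding \cite{Chevalley}. Its ambient space has dimension $2^d$ over $\bbF_q$, or over $\bbF_{q^2}$ if $e=2$.

The index sets are all subsets $A$ of $[d]$. We put $\bar A=[d]\setminus A$ and
\[
L_A=\langle y_i\ (i\in A),\ x_i\ (i\notin A)\rangle,\qquad w(A)=\prod_{j\in A}q^{j-1+e}.
\]
The elements $x_iy_i$ and $y_ix_i$ are complementary idempotents, and those for different $i$ commute. Hence $\Sigma=\bigoplus_A\Sigma_A$, and the projection onto $\Sigma_A$ is $\pm\hat L_A\hat L_{\bar A}$. The vector $x_i$ maps $\Sigma_A$ bijectively onto $\Sigma_{A\setminus\{i\}}$ if $i\in A$, and kills it otherwise. Likewise $y_i$ inserts $i$. Every non-zero vector of $V_0$ maps each $\Sigma_A$ bijectively onto itself.

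For $i<j$ and $\lambda\ne0$, the moves and their maps are as follows.
\begin{enumerate}[(i)]
\item \emph{Replace $j$ by $i$}, with $\nu=\lambda x_jy_i$.
\item \emph{Delete $i$ and $j$}, with $\nu=\lambda x_jx_i$.
\item If $e\ge1$, \emph{delete $j$}, for any $j\in[d]$, with $\nu=x_jv$ and $0\ne v\in V_0$.
\end{enumerate}

\subsection*{Shifted families}
In both geometries, if a move takes $A$ to $A'$, then its maps $\nu$ send $\Sigma_A$ bijectively onto $\Sigma_{A'}$. If it does not apply to $A$, then they kill $\Sigma_A$. The maps $1+\nu$ correspond to the positive root elements of the linear or orthogonal group. We call them \emph{root elements}. They permute the spaces $\Sigma_L$.

A family $\cF$ is \emph{shifted} if it is closed under all moves. We put $w(\cF)=\sum_{A\in\cF}w(A)$.

\begin{lemma}\label{lem:cells}
If $\cF$ is shifted, then $Y(S_\cF)$ is the union of the Schubert cells of the $L_A$ with $A\in\cF$, and $|Y(S_\cF)|=w(\cF)$.
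\end{lemma}
\begin{proof}
By the Bruhat decomposition, the Schubert cells are the orbits on $X$ of the group generated by the root elements. Each cell contains exactly one $L_A$ and has size $w(A)$. The space $S_\cF$ is invariant under this group, and it contains $\Sigma_A$ precisely when $A\in\cF$.
\end{proof}

The shifted families are the ideals of the Bruhat order, so these sets $Y(S_\cF)$ are the unions of Schubert varieties in Theorem \ref{thm:main}.

\begin{lemma}\label{lem:proj}
The projection of $\Sigma_L$ to $\Sigma_A$ is either zero or onto.
\end{lemma}
\begin{proof}
For subspaces this is trivial. Let $L$ be a generator. If $L\cap L_{\bar A}\ne0$, then $\hat L_{\bar A}\hat L=0$. Otherwise $L$ and $L_{\bar A}$ have dual bases, which shows that $\hat L_{\bar A}\hat L\hat L_{\bar A}$ is a non-zero multiple of $\hat L_{\bar A}$. Then $\hat L_{\bar A}\Sigma_L=\hat L_{\bar A}\Sigma$.
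\end{proof}

\section{A Property of Linear Sections}\label{sec:property}

Fix an index $i$. It determines a decomposition $\Sigma=\Sigma^0\oplus\Sigma^1$, a subspace $U\le V$, and linear maps $\nu_v$ of $\Sigma$ for $v\in U$.

For subspaces, put $z=v_i$ and $U=\langle v_j:j\ne i\rangle$. Let $\Sigma^0=\Ext^kU$ and $\Sigma^1=z\wedge\Ext^{k-1}U$. Let $\nu_v$ vanish on $\Sigma^0$ and send $z\wedge\eta$ to $v\wedge\eta$.

For generators, put $U=\langle x_i,y_i\rangle^\perp$, $\Sigma^0=y_i\Sigma$, $\Sigma^1=x_i\Sigma$, and $\nu_v=y_iv$.

The following holds in both cases.
\begin{enumerate}[(P1)]
\item The map $\nu_v$ depends linearly on $v$, kills $\Sigma^0$, and sends $\Sigma^1$ into $\Sigma^0$.
\item The additive group $U$ acts on $X$, with $\Sigma_{v\cdot L}=(1+\nu_v)\Sigma_L$.
\item Every orbit contains an element $L$ with $\Sigma_L\subseteq\Sigma^0$ or $\Sigma_L\subseteq\Sigma^1$.
\end{enumerate}
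For subspaces, $v$ acts by the transvection that fixes $U$ pointwise and sends $z$ to $z+v$. A subspace not contained in $U$ contains a vector $z+v$, which gives (P3). For generators, $v$ acts by conjugation with $1+y_iv$. This sends $x_i$ to $x_i-v-Q(v)y_i$. A generator that does not contain $y_i$ contains a vector of this form, which again gives (P3).

Let $\pi$ be the projection onto $\Sigma^1$. The \emph{compression} of $S\le\Sigma$ at $i$ is
\[
S'=(S\cap\Sigma^0)\oplus\pi(S).
\]
It has the same dimension as $S$.

\begin{lemma}\label{lem:compress}
Every orbit of $U$ has at least as many elements in $Y(S')$ as in $Y(S)$. In particular, $|Y(S')|\ge|Y(S)|$.
\end{lemma}
\begin{proof}
Choose $L$ in the orbit as in (P3). If $\Sigma_L\subseteq\Sigma^0$, then $\Sigma_{v\cdot L}=\Sigma_L$ for all $v$, and $S\cap\Sigma^0=S'\cap\Sigma^0$ gives equality.

Now let $\Sigma_L\subseteq\Sigma^1$. The set $K=\{v\in U:\nu_v\Sigma_L\subseteq S\}$ is a subspace of $U$. We may assume that $v_0\cdot L\in Y(S)$ for some $v_0$. By linearity,
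\[
v\cdot L\in Y(S)\iff v\in v_0+K .
\]
Moreover $\Sigma_L=\pi(\Sigma_{v_0\cdot L})\subseteq S'$. Since $\nu_v\Sigma_L\subseteq\Sigma^0$, we obtain
\[
v\cdot L\in Y(S')\iff v\in K .
\]
All fibres of the map $v\mapsto v\cdot L$ have the same size, so the two counts agree.
\end{proof}

Compression also preserves homogeneous multilinear identities.

\begin{lemma}\label{lem:identity}
Let $\Phi:\Sigma^r\to\bigoplus_cE_c$ be a multilinear map that sends $\Sigma^{b_1}\times\dots\times\Sigma^{b_r}$ into $E_{b_1+\dots+b_r}$ for all $b_j\in\{0,1\}$. If $\Phi$ vanishes whenever all arguments lie in $S$, then the same holds for $S'$.
\end{lemma}
\begin{proof}
For $0\ne\sigma\in S$, call its non-zero component of highest degree its \emph{leading component}. The leading components span $S'$. Let $\sigma_1,\ldots,\sigma_r\in S$ have leading components of degrees $b_1,\ldots,b_r$. The value of $\Phi$ on these components is the component of $\Phi(\sigma_1,\ldots,\sigma_r)=0$ in $E_{b_1+\dots+b_r}$.
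\end{proof}

To classify extremal examples we have to undo compressions. In the geometry of subspaces, put $S(T,h)=\Ext^hT\wedge\Ext^{k-h}V$ for $T\le V$ and $1\le h\le k$. By Lemma \ref{lem:cells}, applied in a suitable basis, $Y(S(T,h))$ consists of the $k$-spaces that meet $T$ in dimension at least $h$.

\begin{lemma}\label{lem:rigid}
Suppose that $S'=S(T,h)$ with $h\le\dim T<n-k+h$, and that $|Y(S)|=|Y(S')|$. Then $S=S(T_1,h)$ for a subspace $T_1$ with $\dim T_1=\dim T$.
\end{lemma}
\begin{proof}
Put $T_0=T\cap U$. We first show that $T\subseteq U$ or $z\in T$. Otherwise $z+v\in T$ for some $v\in U\setminus T_0$. As $\dim T<n-k+h$, there is a $(k-1)$-space $H\le U$ that meets both $T_0$ and $\langle T_0,v\rangle$ in dimension $h-1$. Then $\langle z+v,H\rangle\in Y(S')$. Since $S'$ is invariant under $\pi$, also $\langle z,H\rangle\in Y(S')$. But this space meets $T$ only in $H\cap T_0$, a contradiction.

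Write $S'=S^0\oplus(z\wedge S^1)$ with $S^1\le\Ext^{k-1}U$. There is a linear map $\varphi:S^1\to\Ext^kU/S^0$ such that $S$ is the union of the cosets $z\wedge\eta+\varphi(\eta)$. Equality holds for every orbit in Lemma \ref{lem:compress}. Hence
\begin{equation}\label{eq:phi}
\varphi(\eta)\in U\wedge\eta+S^0\qquad\text{for every decomposable }\eta\in S^1 .
\end{equation}

If $T\subseteq U$, then $U\wedge S^1\subseteq S^0$, and $S^1$ is spanned by decomposable vectors. So $\varphi=0$ and $S=S'$.

Now let $z\in T$. Choose a basis $(b_j)$ of $U$ that contains a basis of $T_0$. The space $S^0$ is spanned by the monomials with at least $h$ factors in $T_0$, and $S^1$ by those with at least $h-1$. By \eqref{eq:phi}, $\varphi$ kills the monomials with at least $h$ factors in $T_0$. For a monomial $b_J$ with exactly $h-1$ such factors,
\[
\varphi(b_J)=\sum_{j\notin J,\ b_j\notin T_0}c_{J,j}\,b_j\wedge b_J+S^0 .
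\]
Let $J$ and $J'$ be two such index sets that differ by one exchange. Then $b_J+b_{J'}$ is decomposable. Applying \eqref{eq:phi} to it and comparing coefficients gives $c_{J,j}=c_{J',j}$ for $j\notin J\cup J'$. For fixed $j$, any two of the sets $J$ that avoid $j$ are connected by such exchanges. So $c_{J,j}=c_j$ depends only on $j$. With $v=\sum c_jb_j$ we get $S=(1+\nu_v)S'=S(\langle T_0,z+v\rangle,h)$.
\end{proof}

\section{Large Linear Sections}\label{sec:main}

Fix a move and a family $\cF$. The \emph{shift} $\cF^*$ is defined as usual: a member $A$ is replaced by its image $A'$ whenever the move applies to $A$ and $A'\notin\cF$.

\begin{lemma}\label{lem:shift}
Let $1+\nu$ be a root element of the move. Then $S_{\cF^*}$ is a compression of $(1+\nu)S_\cF$.
\end{lemma}
\begin{proof}
For subspaces, compress at the inserted index $i$. For generators, compress at the removed index $j$. In both cases $\Sigma_A\subseteq\Sigma^0$ and $\Sigma_{A'}\subseteq\Sigma^1$ whenever the move takes $A$ to $A'$. Put $S=(1+\nu)S_\cF$ and let $A\in\cF$.

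If the move does not apply to $A$, then $\Sigma_A\subseteq S$, so $\Sigma_A\subseteq S'$. If it applies and $A'\in\cF$, then $S$ contains $\Sigma_{A'}$ and $(1+\nu)\Sigma_A$. Hence it contains $\Sigma_A$, and so does $S'$. If it applies and $A'\notin\cF$, then $\Sigma_{A'}=\pi((1+\nu)\Sigma_A)\subseteq S'$. Thus $S_{\cF^*}\subseteq S'$, and the dimensions agree.
\end{proof}

\begin{prop}\label{prop:steps}
Every subspace $S\le\Sigma$ can be transformed into a space $S_\cF$ with $\cF$ shifted by finitely many steps of the following kinds.
\begin{enumerate}[(a)]
\item A compression.
\item The application of a root element.
\item For generators only, the passage to a subspace with the same linear section.
\end{enumerate}
No step increases $\dim S$ or decreases $|Y(S)|$.
\end{prop}
\begin{proof}
Compress once at every index. The projections $\pi$ of the different indices commute, so each compression preserves invariance under the earlier ones. The result is therefore of the form $\bigoplus_AS_A$ with $S_A\le\Sigma_A$. Let $\cF=\{A:S_A=\Sigma_A\}$. By Lemma \ref{lem:proj}, $S_\cF$ has the same linear section. For subspaces it is the same space.

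As long as $\cF$ is not shifted, apply Lemma \ref{lem:shift} to a move under which it is not closed. This decreases $\sum_{A\in\cF}\sum_{a\in A}a$, so the process stops. The last assertion follows from Lemma \ref{lem:compress}.
\end{proof}

The next result is the explicit form of Theorem \ref{thm:main}.

\begin{theorem}\label{thm:explicit}
Let $j$ be at most the number of index sets. The maximum of $|Y(S)|$ over all subspaces $S\le\Sigma$ of dimension at most $j\dim\Sigma_L$ is
\[
\max\{w(\cF):\cF\text{ shifted},\ |\cF|=j\}.
\]
\end{theorem}
\begin{proof}
Proposition \ref{prop:steps} and Lemma \ref{lem:cells} give a shifted family $\cF$ with $|\cF|\le j$ and $|Y(S)|\le w(\cF)$. By adding minimal non-members, we can enlarge it to a shifted family of size $j$. The bound is attained by Lemma \ref{lem:cells}.
\end{proof}

In the language of codes, the $j$-th higher weight of the Grassmann code is
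\[
d_j=\gauss nk-\max\left\{w(\cF):\cF\text{ shifted},\ |\cF|=\binom nk-j\right\}.
\]
This is the statement conjectured in \cite{HJR1,HJR2}.

\section{EKR Sets of Generators}\label{sec:gens}

\begin{theorem}\label{thm:gens}
The maximum size of a $(d,t)$-EKR set in $Q^+(2d-1,q)$, $Q(2d,q)$, or $Q^-(2d+1,q)$ is the maximum of $w(\cF)$ over all shifted families $\cF$ of subsets of $[d]$ such that $|A\triangle B|\le t$ for all $A,B\in\cF$.
\end{theorem}
\begin{proof}
Take $\Sigma=C$, and let $\tau\mapsto\tilde\tau$ be the anti-automorphism of $C$ that fixes $V$. Let $C_0$ be the span of all products of fewer than $d-t$ vectors. For $c\in C_0$ put $\Phi_c(\sigma,\tau)=\tilde\tau c\sigma$.

We claim that all $\Phi_c$ vanish on $\Sigma_L\times\Sigma_M$ if and only if $\dim(L\cap M)\ge d-t$. Both conditions are independent of the basis, so we may assume that $L=L_\emptyset$ and $M=L_A$. The first condition says that $\hat MC_0\Sigma_\emptyset=0$. Now $C_0\Sigma_\emptyset$ is the sum of the $\Sigma_B$ with $|B|<d-t$. The element $\hat M$ is injective on $\Sigma_{\bar A}$ and kills every other $\Sigma_B$. As $|\bar A|=\dim(L\cap M)$, the claim follows.

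Let $Y$ be a $(d,t)$-EKR set and $S=\sum_{L\in Y}\Sigma_L$. Then all $\Phi_c$ vanish on $S\times S$. We check that the steps of Proposition \ref{prop:steps} preserve this property. For step (c) this is clear. A root element $g$ satisfies $\tilde g=g^{-1}$ and $g^{-1}C_0g=C_0$, which settles step (b).

For a compression at $i$, it suffices to consider monomials $c$ in the vectors $x_j$, $y_j$, and a basis of $V_0$. Let $\delta$ be the number of factors $x_i$ minus the number of factors $y_i$. Then $c$ maps $\Sigma^b$ into $\Sigma^{b+\delta}$, which is zero unless $b+\delta\in\{0,1\}$. Also $\tilde\tau\sigma=0$ when $\sigma$ and $\tau$ lie in the same $\Sigma^a$. So $\Phi_c$ vanishes on $\Sigma^b\times\Sigma^a$ unless $a+b=1-\delta$, and Lemma \ref{lem:identity} applies.

We obtain a shifted family $\cF$ with $|Y|\le w(\cF)$ such that all $\Phi_c$ vanish on $S_\cF\times S_\cF$. Since $\dim(L_A\cap L_B)=d-|A\triangle B|$, this vanishing is equivalent to the stated condition on $\cF$. Conversely, it implies that $Y(S_\cF)$ is a $(d,t)$-EKR set, and this set has size $w(\cF)$.
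\end{proof}

\section{Some Inequalities}\label{sec:ineq}

From now on we work in the geometry of subspaces. Put
\[
\gamma(a,b)=q^{-ab}\gauss{a+b}{a},\qquad\gamma_a=\prod_{i=1}^a\frac1{1-q^{-i}} .
\]
The first number is the sum of $q^{-|\mu|}$ over all partitions $\mu$ in an $a\times b$ box. The second is the same sum over all partitions with at most $a$ parts. Hence $\gamma(a,b)$ increases with $a$ and $b$, and $\gamma(a,b)<\gamma_a$ for $a\ge1$. All these numbers are largest for $q=2$, and direct evaluation gives
\begin{equation}\label{eq:gamma}
\gamma_1\le2,\qquad\gamma_a<\tfrac72,\qquad q^{-a}\gamma_a\le\tfrac23\quad(a\ge2).
\end{equation}
For the last inequality, note that $q^{-a}\gamma_a$ decreases with $a$.

\begin{lemma}\label{lem:xi}
Let $2\le u\le k-1$. Let $\xi$ be the sum of $q^{-|\mu|}$ over all partitions $\mu_1\ge\dots\ge\mu_k\ge0$ such that $\mu_{k-i}>i$ for some $i\in[0,u]$. Put $\zeta=0$ if $u=k-1$, and $\zeta=q^{-4}\gamma_1\gamma_{k-1}$ otherwise. Then
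\[
\xi+\zeta<\min\left\{1,\tfrac13\gamma(3,4)\right\}.
\]
\end{lemma}
\begin{proof}
First let $q=2$. We show that $\xi+\zeta<\frac{15}{16}$. This suffices, since $\gamma(3,4)=11811/4096>45/16$.

If $k=3$, then $\zeta=0$, and the partitions that are not counted are $\emptyset$, $(1)$, $(2)$, $(1,1)$, and $(2,1)$. So $\xi=\frac{64}{21}-\frac{17}{8}<\frac{15}{16}$.

Let $k\ge4$, and sort the partitions by the smallest $i$ with $\mu_{k-i}>i$. The contribution of $i=0$ is $2^{-k}\gamma_k<\frac7{32}$. For $i\ge1$ we have $\mu_k=0$, so the contribution is at most $2^{-(k-i)(i+1)}\gamma_{k-i}\gamma_{i-1}$. For $1\le i\le k-2$ we have $(k-i)(i+1)\ge2(k-1)$. These terms therefore add up to at most
\[
\left(\tfrac72+\tfrac{49}{4}(k-3)\right)4^{1-k}<\tfrac14 .
\]
The term $i=k-1$ is less than $\frac7{16}$, and so is $\zeta$. Only one of these two occurs. The total is less than $\frac{29}{32}$.

Now let $q\ge3$. The number $\xi+\zeta$ is a power series in $q^{-1}$ with non-negative coefficients and no term of degree below $3$. So it is less than $(2/q)^3<\frac13$, while $\gamma(3,4)\ge1$.
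\end{proof}

\section{Shifted Families with Small Unions}\label{sec:weighted}

Fix $r\ge3$ and put $s=r-1$. Fix also $h\ge1$ and $\rho\in[0,s-1]$. For $u\ge0$ let
\[
k=h+u,\qquad m=k+su+\rho,\qquad n_0=rk+\rho,\qquad D=k(m-k).
\]
Throughout, $n>m$. A family of $k$-subsets of $[n]$ is \emph{admissible} if it is shifted and the union of any $r$ members has at most $m$ elements. The two basic examples are
\[
\cK=\binom{[m]}{k},\qquad\cC_n=\left\{A\in\binom{[n]}{k}:a_h\le h+\rho\right\}.
\]
We have $w(\cK)=\gauss mk=q^D\gamma(k,m-k)$. The largest member of $\cC_n$ has weight $q^{\tau(n)}$, where $\tau(n)=h\rho+u(n-k)$. Note that $\tau(n_0)=D$. Summing separately over the first $h$ and the last $u$ elements gives
\begin{equation}\label{eq:cover}
w(\cC_n)<q^{\tau(n)}\gamma(h,\rho)\gamma_u\qquad(u\ge1).
\end{equation}

We use induction on $u$. A prime marks the corresponding objects for $u-1$, so $k'=k-1$, $m'=m-r$, and $n_0'=n_0-r$. For $p\in[m+1,n]$ put
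\[
\cF_p=\{A\setminus\{p\}:A\in\cF,\ \max A=p\}.
\]
Then
\begin{equation}\label{eq:links}
w(\cF)=w(\cF\cap\cK)+\sum_{p=m+1}^nq^{p-k}w(\cF_p).
\end{equation}
If $u\ge1$ and $\cF=\cC_n$, then $\cF_p=\cC'_{p-1}$.

\begin{lemma}\label{lem:structure}
Let $\cF$ be admissible. If $u=0$, then $\cF\subseteq\cK$. If $u\ge1$, then the following holds.
\begin{enumerate}[(a)]
\item Each $\cF_p$ is admissible for the parameter $u-1$.
\item If $\cF_p=\cC'_{p-1}$ for some $p$, then $\cC_p\subseteq\cF\subseteq\cC_n$.
\item If $\cF\not\subseteq\cK$, then every $A\in\cF$ has $a_{k-i}<m-si$ for some $i\in[0,u]$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $\cF\not\subseteq\cK$, then $[k-1]\cup\{j\}\in\cF$ for all $j\in[k,m+1]$. For $u=0$ these are $\rho+2\le r$ sets that cover $[m+1]$, which is impossible. Now let $u\ge1$.

(a) Clearly $\cF_p$ is shifted. Suppose that $r$ of its members have a union of more than $m-r$ elements. Add one element of $[p]$ to each in turn, choosing an element outside the current union as long as this has at most $m$ elements. The resulting sets lie in $\cF$, and their union is too large.

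(b) The family $\cF$ contains the largest member of $\cC_p$, so it contains $\cC_p$. If $\cF\not\subseteq\cC_n$, then $[h-1]\cup[h+\rho+1,k+\rho+1]\in\cF$. The rest of $[m+1]$ consists of $[h,h+\rho]$, which has at most $s$ elements, and $[k+\rho+2,m+1]$, which has $su$ elements. It can be covered by $s$ members of $\cC_p$, each made up of $[h-1]$, one element of the first interval, and $u$ elements of the second. This is a contradiction.

(c) Suppose that $a_{k-i}\ge m-si$ for all $i\in[0,u]$. Since $m-su=k+\rho$, the family contains the $s$ sets
\[
[h-1]\cup\{\max\{k,k+\rho-j\}\}\cup\{m-si-j:0\le i<u\},\qquad j\in[0,s-1].
\]
They cover $[k,m]$, because $\rho\le s-1$. Together with $[k-1]\cup\{m+1\}$ they cover $[m+1]$, a contradiction.
\end{proof}

\begin{prop}\label{prop:weighted}
Let $\cF$ be admissible.
\begin{enumerate}[(a)]
\item We have $w(\cF)\le\max\{w(\cK),w(\cC_n)\}$, with equality only if $\cF=\cK$ or $\cF=\cC_n$.
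\item If $u\ge1$, then $w(\cK)>w(\cC_n)$ for $n<n_0$, and $w(\cK)<w(\cC_n)$ for $n>n_0$.
\item If $n\ge n_0+2$ and $\cF\ne\cC_n$, then $w(\cF)\le w(\cC_n)-q^{\tau(n)}$.
\end{enumerate}
\end{prop}
\begin{proof}
For $u=0$ we have $\cF\subseteq\cK=\cC_n$. A proper shifted subfamily misses the largest member, so all assertions hold. Let $u\ge1$, and assume the result for $u-1$.

Let $n>n_0$. Take the largest member of $\cC_n$ and lower its element $n-u+1$ by $0$, $1$, or $2$. As $\tau(n)\ge D+1$, these three sets show that
\[
w(\cC_n)\ge q^D(q+1+q^{-1})\ge\tfrac72q^D>w(\cK).
\]
This is the second half of (b).

Now let $n>m$ be arbitrary and suppose that $\cF\not\subseteq\cK$. Define
\[
R=w\bigl((\cF\cap\cK)\setminus\cC_n\bigr)+\sum_{p=m+1}^nq^{p-k}\max\{0,\ w(\cF_p)-w(\cC'_{p-1})\}.
\]
By \eqref{eq:links}, $w(\cF)\le w(\cC_n)+R$. We claim that
\begin{equation}\label{eq:R}
R<q^D,\qquad\text{and}\qquad w(\cC_n)+R<w(\cK)\quad\text{if }n<n_0 .
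\end{equation}

\textbf{Case $u=1$.} By induction $\cF_p\subseteq\cC'_{p-1}$, so the sum in $R$ vanishes. In Lemma \ref{lem:structure}(c), the alternative $i=1$ means that $A\in\cC_n$. Hence
\[
R\le\gauss{m-1}{k}<q^{D-k}\gamma_k<q^D .
\]
If $n<n_0$, then \eqref{eq:cover} and $\gamma_1\le q$ give
\[
w(\cC_n)<q^D\gamma(k-1,m-k)=q^{m-k}\gauss{m-1}{k-1}=w(\cK)-\gauss{m-1}{k}.
\]

\textbf{Case $u\ge2$.} To $A\in\cK$ attach the partition with parts $\mu_j=m-k+j-a_j$, so that $w(A)=q^{D-|\mu|}$. The inequality $a_{k-i}<m-si$ says that $\mu_{k-i}>(s-1)i\ge i$. By Lemma \ref{lem:structure}(c), the first term of $R$ is thus at most $\xi q^D$.

By induction, the summand for $p$ vanishes when $p-1>n_0'$. So only the indices $p$ with $m<p\le n_0-s$ contribute. There are none if $h=1$, because $n_0-m=sh$. If $h\ge2$, then their total contribution is at most
\[
w(\cK')\sum_{p\le n_0-s}q^{p-k}\le\gamma_{k-1}q^{(k-1)(m-k-s)}\cdot\gamma_1q^{n_0-s-k}=\gamma_1\gamma_{k-1}q^{D-su}\le\zeta q^D .
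\]
Therefore $R\le(\xi+\zeta)q^D$. We have $k\ge3$ and $m-k\ge4$, so $w(\cK)\ge q^D\gamma(3,4)$. Lemma \ref{lem:xi} now gives $R<q^D$ and $R<\frac13w(\cK)$. If $n<n_0$, then \eqref{eq:cover} and \eqref{eq:gamma} give
\[
w(\cC_n)<q^{-u}\gamma_u\cdot q^D\gamma(h,\rho)\le\tfrac23w(\cK).
\]
This proves \eqref{eq:R}.

For $n<n_0$, it follows that $w(\cF)<w(\cK)$ whenever $\cF\not\subseteq\cK$. This gives (a) in that range. Taking $\cF=\cC_n$ gives the first half of (b).

Let $n\ge n_0$, and suppose that $\cF$ lies in neither $\cK$ nor $\cC_n$. By Lemma \ref{lem:structure}(b), $\cF_{n_0}\ne\cC'_{n_0-1}$. As $n_0-1=n_0'+s\ge n_0'+2$, part (c) of the induction hypothesis applies to $\cF_{n_0}$. It shows that the term $p=n_0$ in \eqref{eq:links} is smaller than the corresponding term for $\cC_n$ by at least $q^{n_0-k+\tau'(n_0-1)}=q^D$. Hence
\[
w(\cF)\le w(\cC_n)+R-q^D<w(\cC_n).
\]
This completes the proof of (a).

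Finally, let $n\ge n_0+2$ and $\cF\ne\cC_n$. By (a) and (b), the members of $\cF$ inside $[n-1]$ have total weight at most $w(\cC_{n-1})$. By Lemma \ref{lem:structure}(b), $\cF_n\ne\cC'_{n-1}$. So induction gives
\[
w(\cF)\le w(\cC_{n-1})+q^{n-k}\left(w(\cC'_{n-1})-q^{\tau'(n-1)}\right)=w(\cC_n)-q^{\tau(n)} .\qedhere
\]
\end{proof}

\section{Proof of the Intersection Theorem}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:rwise}]
Put $h=k-u$, which is positive because $m<rk$. The two examples are $Y(S_\cK)$ and $Y(S_{\cC_n})$, and both satisfy the span condition. They have sizes $w(\cK)$ and $w(\cC_n)$. Thus
\[
|Y|\ge\max\{w(\cK),w(\cC_n)\},
\]
and Proposition \ref{prop:weighted}(b) compares the two sizes.

For $J\subseteq[n]$, let $\partial_J$ denote contraction with the dual basis vectors indexed by $J$. Consider the multilinear maps
\[
\Phi(\sigma_1,\ldots,\sigma_r)=\partial_{J_1}\sigma_1\wedge\dots\wedge\partial_{J_r}\sigma_r,\qquad |J_1|+\dots+|J_r|=rk-m-1 .
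\]
The contractions of $\Sigma_L$ of degree $j$ span $\Ext^{k-j}L$. So the values of these maps on $\Sigma_{L_1}\times\dots\times\Sigma_{L_r}$ span $\Ext^{m+1}(L_1+\dots+L_r)$. They all vanish if and only if $L_1,\ldots,L_r$ span at most $m$ dimensions.

Let $S=\sum_{L\in Y}\Sigma_L$. All the maps $\Phi$ vanish when their arguments lie in $S$. This property does not depend on the basis of $V$, so root elements preserve it. Compressions preserve it by Lemma \ref{lem:identity}, since each $\Phi$ is homogeneous with respect to the degree in $v_i$. Proposition \ref{prop:steps} therefore transforms $S$ into $S_\cF$ for an admissible family $\cF$. By Proposition \ref{prop:weighted}(a),
\[
|Y|\le|Y(S)|\le w(\cF)\le\max\{w(\cK),w(\cC_n)\}\le|Y|.
\]
So $Y=Y(S)$, no step changes the size of the linear section, and $\cF$ is $\cK$ or $\cC_n$.

In the first case $S_\cF=S(T,k)$ with $\dim T=m$. In the second case $S_\cF=S(T,h)$ with $\dim T=h+\rho$. As $k+\rho\le m<n$, Lemma \ref{lem:rigid} applies in both cases. Going backwards through the steps, we see that $S$ has the same form as $S_\cF$. Hence $Y$ is one of the two examples.
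\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:matching}]
For $s=1$ this is Theorem \ref{thm:FW}. For $s\ge2$, apply Theorem \ref{thm:rwise} with $r=s+1$ and $m=rk-1$. Then $u=k-1$ and $\rho=s-1$. The second example consists of the $k$-spaces that meet a fixed $s$-space non-trivially, and there are $\gauss nk-q^{ks}\gauss{n-s}{k}$ of these.
\end{proof}

\section{Conclusions}

The argument rests on one feature of the two embeddings: along the orbits in Lemma \ref{lem:compress}, membership in a subspace is an affine linear condition. For Hermitian polar spaces, and for symplectic polar spaces of odd order, the corresponding condition is quadratic. This is a real obstruction. For odd $q$, the Pl\"ucker embedding identifies the generators of $W(3,q)$ with the points of $Q(4,q)$. A hyperplane can contain $(q+1)^2$ of these points, whereas a proper union of Schubert varieties has at most $q^2+q+1$.

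In particular, this paper does not settle the classification of the largest $(d,t)$-EKR sets asked for in \cite{IM}. For quadrics we have only reduced the determination of their size to a problem on sets. For the remaining polar spaces our method gives nothing. We nevertheless expect the reduction to hold there.

\begin{conjecture}
In every finite classical polar space of rank $d$ and for every $t$, some largest $(d,t)$-EKR set is a union of Schubert cells belonging to one flag.
\end{conjecture}

\end{document}
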